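\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\def\R{\mathbb R}
\def\mX{\mathbb X}
\def\mD{\mathbb D}
\def\mP{\mathbb P}
\def\mE{\mathbb E}
\def\bP{\mathbf P}
\def\bE{\mathbf E}
\def\sL{\mathscr L}
\def\sC{\mathscr C}
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\1{\mathbf 1}
\def\a{\alpha}
\def\d{\,\mathrm d}
\def\<{\langle}
\def\>{\rangle}
\def\var{\mathrm{var}}
\def\le{\leqslant}
\def\ge{\geqslant}
\allowdisplaybreaks

\begin{document}
\title[Random drifts in the whole subcritical range]{Nonlocal equations with random drift in the whole subcritical range and the martingale problem}
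\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the Markov process generated by an operator of order $\alpha\in(1,2]$ plus a random distributional drift, in the whole range allowed by scaling. For Gaussian drifts of regularity $\beta$ in dimension $d\ge2$ this range is $\beta>1-\alpha$, whereas earlier constructions without structural conditions need $\beta>2(1-\alpha)/3$. After a deterministic renormalization, the regularized transition probabilities converge in total variation and the limiting martingale problem is well posed. For stationary symmetric data no renormalization is needed, and the process is a weak solution of the SDE.
\end{abstract}
\maketitle

\section{Introduction and Main Result}

This paper concerns the equation
\begin{equation}\label{PDE}
\partial_tu+\sL u+b\cdot\nabla u+f=0\quad\text{in }[0,1]\times\R^d
\end{equation}
and the Markov process attached to it. The drift $b$ is a distribution and $\sL$ has order $\a\in(1,2]$. The model cases are the Laplacian and
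$$
\sL^\a_\kappa f(x)=\int_{\R^d}\big(f(x+z)-f(x)-z\cdot\nabla f(x)\big)\frac{\kappa(x,z)}{|z|^{d+\a}}\d z .
$$

The basic question is how rough $b$ may be. Let $\sC^\beta=B^\beta_{\infty,\infty}$. By scaling, a drift in $\sC^\beta$ is weaker than $\sL$ at small scales when $\beta>1-\a$. The classical theory covers half of the negative part of this range, namely $\beta>(1-\a)/2$. This is due to Flandoli, Issoglio and Russo \cite{FIR} and Zhang and Zhao \cite{ZZ} for $\a=2$. For $\a<2$ it is due to Athreya, Butkovsky and Mytnik \cite{ABM}, Ling and Zhao \cite{LZ}, and Chaudru de Raynal and Menozzi \cite{CM}. Below this threshold the product $b\cdot\nabla u$ is not defined in general, and one turns to random drifts. With rough paths and paracontrolled calculus, Delarue and Diel \cite{DD}, Cannizzaro and Chouk \cite{CC}, and Kremp and Perkowski \cite{KP1,KP2} reached $\beta>2(1-\a)/3$. Rougher drifts have been treated when they have a special structure, such as gradients for $\a=2$ \cite{Ma} or fields with controlled divergence \cite{GP,HW,HZ}.

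We reach $\beta>1-\a$ with no such structure. The assumptions are as follows.

\begin{assumption}\label{A1}
The operator $\sL$ is of one of three types.
\begin{enumerate}[(a)]
\item $\sL$ generates a centred $\a$-stable L\'evy process, $\a\in(1,2]$, which is not supported by a proper subspace. The L\'evy measure may be singular.
\item $\sL=\sL^\a_\kappa$ with $\a\in(1,2)$. Here $\kappa$ is bounded between positive constants, measurable and even in $z$, and H\"older continuous in $x$ uniformly in $z$.
\item $\a=2$ and $\sL=a^{ij}(x)\partial_i\partial_j$, with $a$ bounded, uniformly elliptic and H\"older continuous.
\end{enumerate}
\end{assumption}

The H\"older exponents in (b) and (c) may be arbitrarily small. Let $b$ be a random $\R^d$-valued distribution on $\R\times\R^d$, defined on $(\Omega,\bP)$. For a cylindrical functional $F=\Phi(\<b,\varphi_1\>,\dots,\<b,\varphi_n\>)$ put $DF=\sum_i\partial_i\Phi\,\varphi_i$.

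\begin{assumption}\label{A2}
There are $\Lambda>0$ and $p,q\in(1,\infty]$ with
\begin{equation}\label{KR}
\frac dp+\frac\a q<\a-1
\end{equation}
such that, with $\mX=L^{q'}(\R;L^{p'}(\R^d))$ and $p',q'$ the conjugate exponents,
\begin{align}
\bE\<b,\varphi\>^2&\le\Lambda\|\varphi\|_\mX^2&&\text{for all }\varphi\in C_c^\infty,\tag{\bf H$_1$}\label{H1}\\
\mathrm{Var}\,F&\le\Lambda\,\bE\|DF\|_\mX^2&&\text{for all cylindrical $F$ with }\Phi\in C^1_b.\tag{\bf H$_2$}\label{H2}
\end{align}
\end{assumption}

For Gaussian $b$, \eqref{H2} follows from \eqref{H1} by the Gaussian Poincar\'e inequality. Inequality \eqref{KR} is the condition of Krylov and R\"ockner \cite{KR}. However, a centred Gaussian drift need not lie in $L^q_tL^p_x$: only its Cameron--Martin space has to. Stationarity is not assumed.

Let $\eta_k\in C_c^\infty(\R^{1+d})$ be probability densities whose supports shrink to the origin, and put $b_k=b*\eta_k$. We call the data \emph{symmetric} if $\sL$ is symmetric and of type (a), each $\eta_k$ is even in $x$, and the law of $b$ is invariant under spatial translations and under $b\mapsto-b(t,-x)$.

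\begin{theorem}\label{Main}
Let Assumptions \ref{A1} and \ref{A2} hold. There are deterministic bounded Borel vector fields $c_k$ and a random Markov transition function $(Q_{s,t})_{0\le s\le t\le1}$ on $\R^d$ with the following properties.
\begin{enumerate}
\item Let $Q^k$ be the transition function of $\sL+(b_k+c_k)\cdot\nabla$. For every $R>0$,
\begin{equation}\label{TV}
\sup_{0\le s\le t\le1}\ \sup_{|x|\le R}\|Q^k_{s,t}(x,\cdot)-Q_{s,t}(x,\cdot)\|_\var\longrightarrow0\quad\text{in $\bP$-probability}.
\end{equation}
The limit does not depend on $(\eta_k)$. Almost surely, for $s<t$, the probability measure $Q_{s,t}(x,\cdot)$ has a density and is continuous in $(s,t,x)$ in total variation.
\item The random part of the generator of $Q$ is that of $b\cdot\nabla$. Precisely, let $f\in C_c^\infty(\R^d)$, $h=2^{-i}$, and $G_hf(t,\cdot)=h^{-1}(Q_{u,u+h}f-f)$ with $u=h\lfloor t/h\rfloor$. For $\varphi\in C_c^\infty((0,1)\times\R^d)$, as $h\to0$,
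$$
\<G_hf-\bE G_hf,\varphi\>\longrightarrow\<(b-\bE b)\cdot\nabla f,\varphi\>\quad\text{in }L^2(\bP).
$$
\item If $b$ does not depend on time, neither does $c_k$. If $\sL$ is of type (a) and $b$ is stationary in space and time, $c_k$ is constant. If the data are symmetric, $c_k=0$.
\end{enumerate}
\end{theorem}

In particular, the solutions of the regularized equations \eqref{PDE} converge. As in \cite{DD,CC,KP1}, their limits serve as test functions for the martingale problem, see Definition \ref{DefMP}. Write $\mD=D([0,1];\R^d)$, and let $X$ be the canonical process. Let $\mP^k_{s,x}$ be the law of the process with transition function $Q^k$ started at $(s,x)$.

\begin{corollary}\label{CorMP}
Under Assumptions \ref{A1} and \ref{A2}, almost surely the martingale problem has exactly one solution $\mP_{s,x}$ for every $(s,x)$. For each $(s,x)$, $\mP^k_{s,x}\to\mP_{s,x}$ weakly on $\mD$, in $\bP$-probability.
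\end{corollary}

Next consider the SDE
\begin{equation}\label{SDE}
X_t=x+\int_0^tb(s,X_s)\d s+Z_t .
\end{equation}

\begin{theorem}\label{ThSDE}
Let Assumptions \ref{A1} and \ref{A2} hold, let the data be symmetric, and let $x\in\R^d$. Then $A_t=\lim_k\int_0^tb_k(s,X_s)\d s$ exists uniformly in $t$, in probability under $\bP\otimes\mP_{0,x}$. For almost every $b$, under $\mP_{0,x}$ the process $Z=X-x-A$ is a L\'evy process with generator $\sL$ in the filtration of $X$. Thus $X$ is a weak solution of \eqref{SDE}.
\end{theorem}

The main example is the following.

\begin{corollary}\label{CorG}
Let $d\ge2$, $\a\in(1,2]$ and $1-\a<\beta<0$. Let $Z$ be any nondegenerate symmetric $\a$-stable process. Let $b$ be a centred stationary Gaussian field on $\R^d$ whose spectral density matrix is real and bounded by $C|\xi|^{-d-2\beta}$. For even mollifiers, the laws of the solutions of $\mathrm dX=b_k(X)\d t+\mathrm dZ$, $X_0=x$, converge in $\bP$-probability. The limit is a strong Feller process which does not depend on the mollifiers. It is the unique solution of the martingale problem and a weak solution of \eqref{SDE}.
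\end{corollary}

Indeed, $-d/2<\beta<0$, so $L^{p'}\subset\dot H^{-d/2-\beta}$ for $p=d/|\beta|$. Hence \eqref{H1} holds with $q=\infty$, and \eqref{KR} reads $\beta>1-\a$. A real spectral density gives the reflection symmetry. If the density is comparable to $|\xi|^{-d-2\beta}$ at infinity, the samples of $b$ lie locally in $\sC^{\beta-\varepsilon}$ and not in $\sC^{\beta+\varepsilon}$.

\begin{remark}
(i) In Theorem \ref{Main}, \eqref{KR} cannot be relaxed to a non-strict inequality. Take $d=\a=2$ and let $b$ be the curl of the Gaussian free field. The data are symmetric, and \eqref{H1} holds with $p=2$, $q=\infty$. By scaling and the theorem of Armstrong, Bou-Rabee and Kuusi \cite{ABK}, the diffusion regularized at scale $\varepsilon$ moves a distance of order $|\log\varepsilon|^{1/4}$ in unit time. We make no claim about the critical case when $\a<2$.

(ii) Uniqueness is asserted for the martingale problem, not for all processes that satisfy the conclusion of Theorem \ref{ThSDE}; see \cite{KP2} for this distinction. Also, type (b) asks for stronger ellipticity than \cite{LZ} does.
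\end{remark}

The proof never multiplies two distributions. We expand the transition kernel in the perturbation series used for function-valued drifts, as in Bogdan and Jakubowski \cite{BJ}. The derivative of the $n$-th term with respect to $b$ is a pointwise product of lower terms, and \eqref{KR} is exactly what puts this product in $\mX$. This controls the fluctuation. The Chapman--Kolmogorov identity controls the mean, up to a vector field which becomes the counterterm. Finitely many terms then determine the process.

Several of these ideas come from elsewhere. Induction through a Poincar\'e inequality is the method of Linares, Otto, Tempelmayr and Tsatsoulis \cite{LOTT}; see also \cite{HS}. Renormalizing transition kernels scale by scale goes back to Bricmont and Kupiainen \cite{BK}, and our choice of counterterms is close in spirit to Duch's \cite{Du}. The last step is a form of Lyons' extension theorem \cite{Ly} and of the sewing lemma of \cite{FPM}. For $\sL=\Delta^{\a/2}$ and suitable stationary periodic drifts, the renormalization of \eqref{PDE} itself is within the scope of the general theories \cite{Ha,HS,Du}. These need smoothness of the kernel or the symbol that singular L\'evy measures and H\"older coefficients do not provide. We know of no earlier construction of the process in the range of Corollary \ref{CorG}, even for Brownian noise.

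Section 2 collects kernel estimates. Section 3 constructs the counterterms and bounds the perturbation series. Theorem \ref{Main} is proved in Section 4, and Corollary \ref{CorMP} and Theorem \ref{ThSDE} in Section 5.

\section{Preliminary}

We identify a kernel $U(x,y)$ with the operator $Uf(x)=\int U(x,y)f(y)\d y$, and $\nabla$ acts on the first variable. We write $\|U(x)\|_\var$ for the total variation of $U(x,\cdot)$, $\|\cdot\|_m$ for the norm of $L^m(\bP)$, and $\<x\>=(1+|x|^2)^{1/2}$. The heat kernel of $\sL$ is $P_t(x,y)$.

\begin{lemma}\label{LeHK}
There is a convolution semigroup of bounded probability densities $\Theta_t(x)=t^{-d/\a}\Theta_1(t^{-1/\a}x)$, with finite moments of all orders less than $\a$, such that
\begin{gather}
\Theta_s\le C\Theta_t\ \ (s\le t\le2s),\qquad\Theta_t(x+z)\le C\Theta_{2t}(x)\ \ (|z|\le t^{1/\a}),\label{T1}\\
\int_{|z|>t^{1/\a}}\Theta_{Lh}(z)\Theta_{Lt}(x-z)\d z\le C_L\frac ht\,\Theta_{3Lt}(x)\quad(h\le t,\ L\ge1),\label{T2}\\
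\|\Theta_s(\cdot)\Theta_t(x-\cdot)\|_{L^{p'}}\le C(s\wedge t)^{-\frac d{\a p}}\Theta_{s+t}(x).\label{T3}
\end{gather}
Moreover, for some $L$ and all $t\le1$, $i,j\in\{0,1\}$, $a\in(1,\a)$ and $|z|\le t^{1/\a}$,
\begin{align}
|\partial_t^i\nabla^jP_t(x,y)|&\le Ct^{-i-j/\a}\Theta_{Lt}(y-x),\label{P1}\\
|\nabla P_t(x+z,y)-\nabla P_t(x,y)|&\le C_a|z|^{a-1}t^{-a/\a}\Theta_{Lt}(y-x).\label{P2}
\end{align}
\end{lemma}

\begin{proof}
It suffices to prove \eqref{T2} for $L=1$. Indeed, if $Lh\le t$ one then convolves with $\Theta_{(L-1)t}$, and if $Lh>t$ the semigroup property is enough. The case $i=j=1$ of \eqref{P1} follows from the others, since $\nabla P_{s+t}=(\nabla P_s)P_t$.

For $\a=2$ let $\Theta$ be the Gaussian kernel. Then \eqref{T1}--\eqref{T3} are direct computations. The classical Gaussian bounds for $\nabla^jP_t$, $j\le2$, give the rest \cite{Fr}.

Let $\a<2$, and let $p^\circ_t$ be the heat kernel of $\Delta^{\a/2}$, so that $p^\circ_1\asymp\<x\>^{-d-\a}$. In case (a) write $P_t(x,y)=p_t(y-x)$ and take $\Theta_t=p_t*p_t^\circ$. In case (b) take $\Theta_t=p^\circ_t$. In both cases $\Theta$ is a stable semigroup and
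\begin{equation}\label{slow}
\Theta_1(x+z)\le C\<z\>^{d+\a}\Theta_1(x).
\end{equation}
This gives \eqref{T1}. The function in \eqref{T3} has integral $\Theta_{s+t}(x)$ and varies by a bounded factor on balls of radius $(s\wedge t)^{1/\a}$. This bounds its supremum, and \eqref{T3} follows by interpolation.

For \eqref{T2} we may take $t=1$. Write $\Theta_h=\phi_h*\pi_h$, where $\pi_h$ is the compound Poisson law of the jumps larger than $1$. For $h\le1$ we have $\pi_h\le\delta_0+Ch\pi_1$, and $\int_{|z|>1}|z|^M\phi_h\le C_Mh$ for every $M$. By \eqref{slow}, $\phi_h*\Theta_1\asymp\Theta_1$, and so $\pi_1*\Theta_1\le C\Theta_2$. Hence the left side of \eqref{T2} is at most $Ch(\Theta_1+\pi_1*\Theta_1)\le Ch\Theta_2$.

In case (a) split $p_1=\phi*\pi$ in the same way. By nondegeneracy $\phi$ is a Schwartz function. Thus $|\nabla^j\phi|\le C_j\,\phi*p^\circ_1$, and $|\nabla^jp_1|\le C_j\Theta_1$ for every $j$. On $\{|z|>1\}$ the L\'evy measure of $\sL$ is at most $C\pi_1$, so also $|\sL^*p_1|\le C\Theta_2$. Scaling gives \eqref{P1} and \eqref{P2}.

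In case (b), Chen and Zhang \cite[Theorem 1.1]{CZ1}, \cite[Theorem 1.1]{CZ2} prove
$$
P_t+t^{1/\a}|\nabla P_t|+t|\partial_tP_t|+t|\Delta^{\a/2}_xP_t|\le Cp^\circ_t(y-x).
$$
To get \eqref{P2}, put $f=P_t(\cdot,y)$, write $f=p_t^\circ*f-\int_0^tp^\circ_r*\Delta^{\a/2}f\d r$, and use
$|\nabla p^\circ_r(x+z)-\nabla p^\circ_r(x)|\le C|z|^{a-1}r^{-a/\a}(p^\circ_r(x+z)+p^\circ_r(x))$.
\end{proof}

From now on, ``$\lesssim\lambda\Theta_t$'' means ``$\le C\lambda\Theta_{Lt}(y-x)$''. The constants $C$ and $L$ may grow from line to line, which \eqref{T1} allows. They never depend on $k$, on the time variables, or on $x,y$. A constant that may depend on $k$ is written $C_k$.

\begin{definition}
For a possibly random kernel $U$ of class $C^1$ in $x$, we write $U=\cO_\tau(\lambda)$ if $U1$ is constant and
$$
\|\nabla^jU(x,y)\|_m\lesssim\lambda\tau^{-j/\a}\Theta_\tau\qquad\text{for $j=0,1$ and every }m<\infty .
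$$
A kernel depending on $k$ is \emph{convergent} if $\nabla^jU(x,y)$ converges in $L^m(\bP)$ as $k\to\infty$, for all $x,y$, $j=0,1$ and $m<\infty$.
\end{definition}

\begin{lemma}\label{LeProd}
\begin{enumerate}
\item If $U=\cO_\sigma(\lambda)$ and $V=\cO_\tau(\lambda')$, then $UV=\cO_{\sigma+\tau}(\lambda\lambda')$. If $U$ and $V$ are also convergent, with $\lambda,\lambda'$ independent of $k$, then so is $UV$.
\item Let $U=\cO_h(\lambda)$ be deterministic with $U1=0$, and put $\mu(x)=\int(y-x)U(x,y)\d y$. Then $|\mu|\le C\lambda h^{1/\a}$, and for $h\le t\le1$ and $a\in(1,\a)$,
$$
|UP_t-\mu\cdot\nabla P_t|\lesssim\lambda(h/t)^{a/\a}\Theta_t .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) H\"older's inequality and the semigroup property give the bound, unless $j=1$ and $\sigma<\tau$. In that case $(\nabla U)1=0$ gives
$$
\nabla(UV)(x,y)=\int(\nabla U)(x,x+z)\,[V(x+z,y)-V(x,y)]\d z .
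$$
For $|z|\le\tau^{1/\a}$ use the bound on $\nabla V$, \eqref{T1}, and the first moment of $\Theta_{L\sigma}$. For $|z|>\tau^{1/\a}$ estimate the two terms separately, by \eqref{T2} and by Markov's inequality. The result is $\lesssim\lambda\lambda'\sigma^{-1/\a}(\sigma/\tau)^{1/\a}\Theta_\tau$, as required. Convergence follows by dominated convergence.

(2) The kernel to be estimated is
$$
\int U(x,x+z)\,[P_t(x+z,y)-P_t(x,y)-z\cdot\nabla P_t(x,y)]\d z .
$$
Split at $|z|=t^{1/\a}$ in the same way, now using \eqref{P2} and the moment of order $a$.
\end{proof}

We use the following classical facts about function-valued drifts.

\begin{lemma}\label{LeCl}
Let $B$ be Borel with $|B(t,x)|\le C\<x\>^{1/2}$. The martingale problem for $\sL+B\cdot\nabla$ is well posed and defines a strong Markov process. Its transition function satisfies $Q^B_{s,t}\<\cdot\>\le C_B\<\cdot\>$ and
\begin{equation}\label{Duh}
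Q^B_{s,t}f=P_{t-s}f+\int_s^tQ^B_{s,r}(B_r\cdot\nabla P_{t-r}f)\d r,\qquad|f|\le C\<\cdot\>^{1/2}.
\end{equation}
For $s<t$, $Q^B_{s,t}(x,\cdot)$ has a density and is continuous in $(s,t,x)$ in total variation.
\end{lemma}

\begin{proof}
For bounded $B$ and $f$, well-posedness and \eqref{Duh} are known: see \cite{Ji} in case (a), \cite{MP,CZ2} in case (b), and \cite{SV} for $\a=2$. They extend by localization, because $(\sL+B\cdot\nabla)\<x\>\le C_B\<x\>$. By \eqref{Duh}, $Q^B_{s,t}$ is close in total variation to $P_{s'-s}Q^B_{s',t'}P_{t-t'}$ when $s'-s$ and $t-t'$ are small, locally uniformly in $x$. The latter kernel has the last two properties by \eqref{P1}.
\end{proof}

By a \emph{polynomial} in $b_k$ we mean a finite sum of constants and terms
$$
\int\psi(\zeta_1,\dots,\zeta_\ell)\,b_k(\zeta_1)\cdots b_k(\zeta_\ell)\d\zeta ,
$$
with deterministic tensor-valued $\psi\in L^1$ and $\zeta_i\in\R^{1+d}$. For such $F$, let $\partial F(r,z)$ be its derivative with respect to $b_k(r,z)$. Then $DF=\check\eta_k*\partial F$, where $\check\eta_k(\zeta)=\eta_k(-\zeta)$. The same applies to polynomials in two fields $b_k,b_l$.

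\begin{lemma}\label{LePo}
For $m\ge4\vee p'\vee q'$ and every polynomial $F$,
$$
\|F-\bE F\|_m\le C_m\big\|\|DF\|_\mX\big\|_m\le C_m\big\|\|DF\|_m\big\|_\mX .
$$
Also, $\varphi\mapsto\<b,\varphi\>$ extends to a bounded map from $\mX$ to $L^m(\bP)$.
\end{lemma}

\begin{proof}
Let $F$ be bounded, cylindrical and centred. Applying \eqref{H2} to $|F|^{m/2}$ gives
$$
\|F\|_m^m\le\|F\|_{m/2}^m+C\|F\|_m^{m-2}\big\|\|DF\|_\mX\big\|_m^2 .
$$
Interpolate $\|F\|_{m/2}$ between $\|F\|_2$ and $\|F\|_m$, and use \eqref{H2} again. This proves the first inequality for such $F$. By truncation it holds for linear $F$, which with \eqref{H1} gives the last claim, and then for cylindrical polynomials. A general polynomial is a Bochner integral of cylindrical ones in the norm $\|F\|_m+\|\|DF\|_\mX\|_m$. The second inequality is Minkowski's.
\end{proof}

\section{The Renormalized Perturbation Series}

Put
$$
\rho=1-\frac1\a,\qquad\gamma_*=\rho-\frac1q-\frac d{\a p}.
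$$
By \eqref{KR}, $0<\gamma_*\le\rho$. Fix $\gamma\in(0,\gamma_*)$ such that $\rho/\gamma$ is not an integer, and let $n_0=\lfloor\rho/\gamma\rfloor$. From now on $h$ ranges over $\{1,\frac12,\frac14,\dots\}$. Dyadic intervals $I=[u,v)\subset[0,1)$ have left and right halves $I'$ and $I''$, and we abbreviate $U_{u,v}$ to $U_I$.

\subsection{The series for fixed $k$}
Let $B^1=b_k$. The fields $B^2,\dots,B^{n_0}$ will be deterministic and bounded, and $B^n=0$ for $n>n_0$. The counterterm will be $c_k=B^2+\dots+B^{n_0}$. We drop the index $k$ where possible.

A \emph{word} of length $\ell$ and degree $n_1+\dots+n_\ell$ is a kernel
$$
\int_{s<r_1<\dots<r_\ell<t}P_{r_1-s}\,(B^{n_1}_{r_1}\cdot\nabla P_{r_2-r_1})\cdots(B^{n_\ell}_{r_\ell}\cdot\nabla P_{t-r_\ell})\d r .
$$
Let $T^0_{s,t}=P_{t-s}$, and let $T^n_{s,t}$ be the sum of all words of degree $n$.

For fixed $k$, the moments of $b_k$ and of its derivatives are bounded uniformly in $(t,x)$. By Sobolev embedding, almost surely
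\begin{equation}\label{growth}
\sup_{t\in[0,1],\,x\in\R^d}\<x\>^{-\varepsilon}|b_k(t,x)|<\infty\quad\text{for every }\varepsilon>0 .
\end{equation}
By \eqref{P1} the words converge absolutely and are $C^1$ in $x$. With $\tau=t-s$,
\begin{equation}\label{crude}
\text{a word of length $\ell$ is }\cO_\tau(C_k\tau^{\ell\rho}).
\end{equation}
Splitting the time simplex at $r$, and differentiating one factor $B^1$, we get
\begin{gather}
T^n_{s,t}=\sum_{i=0}^nT^i_{s,r}T^{n-i}_{r,t},\qquad T^n_{s,t}1=0\ \ (n\ge1),\label{Chen}\\
\partial\big[\nabla^jT^n_{s,t}(x,y)\big](r,z)=\1_{(s,t)}(r)\sum_{i=0}^{n-1}\nabla^jT^i_{s,r}(x,z)\,\nabla T^{n-1-i}_{r,t}(z,y).\label{Der}
\end{gather}
For a deterministic bounded field $w$ we write
\begin{equation}\label{Iw}
\cI_{s,t}[w]=\int_s^tP_{r-s}(w_r\cdot\nabla P_{t-r})\d r=\cO_\tau(\|w\|_\infty\tau^\rho).
\end{equation}

The next lemma says that many small-scale perturbations act like a drift. It has $\tau/h$ terms, but the error grows only like $(\tau/h)^\gamma$.

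\begin{lemma}\label{LeRie}
Let $J=[s,t)$ be dyadic of length $\tau\ge h$. For each dyadic $I=[u,v)\subset J$ of length $h$, let $U_I=\cO_h(\lambda)$ be deterministic with $U_I1=0$. Put
\begin{equation}\label{defw}
w(r,x)=\frac1h\int(y-x)U_I(x,y)\d y\qquad\text{for }r\in I .
\end{equation}
Then $\|w\|_\infty\le C\lambda h^{-\rho}$ and
$$
\sum_IP_{u-s}U_IP_{t-v}-\cI_J[w]=\cO_\tau\big(\lambda(\tau/h)^\gamma\big).
$$
\end{lemma}

\begin{proof}
The bound on $w$ is in Lemma \ref{LeProd}(2). Let $E_I=P_{u-s}U_IP_{t-v}-\cI_J[\1_Iw]$.

If $I$ is the first or last interval, then $E_I=\cO_\tau(\lambda)$. For the first term this is Lemma \ref{LeProd}(1). For the second it follows from
$$
h^{-\rho}\int_I(r-s)^{-j/\a}(t-r)^{-1/\a}\d r\le C\tau^{-j/\a}.
$$

Otherwise $u-s=ih$ and $t-v=i'h$, with $i,i'\ge1$ and $i+i'+1=\tau/h$. By Lemma \ref{LeProd}(2) with $a=\a(1-\gamma)\in(1,\a)$, we may replace $U_IP_{t-v}$ by $hw_u\cdot\nabla P_{t-v}$. By \eqref{P1} for the time derivative, we may then replace $u$ and $v$ by any $r\in I$. Collecting the errors,
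$$
|\nabla^jE_I|\lesssim\lambda(ih)^{-j/\a}\Big[(i')^{\gamma-1}+(i')^{-1/\a}\Big(\frac1i+\frac1{i'}\Big)\Big]\Theta_\tau .
$$
Finally $\sum i^{-j/\a}(i')^{\gamma-1}\le C(\tau/h)^{\gamma-j/\a}$ and $\sum i^{-1-j/\a}(i')^{-1/\a}\le C(\tau/h)^{-j/\a}$.
\end{proof}

\subsection{Bounds uniform in $k$}

\begin{theorem}\label{ThT}
The fields $B^2,\dots,B^{n_0}$ can be chosen, depending only on $\sL$, $\gamma$ and the law of $b_k$, so that for all $n\ge0$ and $0\le s<t\le1$,
\begin{equation}\label{Tn}
T^n_{s,t}=\cO_{t-s}\big((t-s)^{n\gamma}\big),\quad\text{and $T^n_{s,t}$ is convergent.}
\end{equation}
Their sum $c_k$ has the properties in Theorem \ref{Main}(3).
\end{theorem}

\begin{proof}
We use induction on $n$. The case $n=0$ is \eqref{P1}. Suppose that $B^i$ has been chosen and \eqref{Tn} holds for all degrees $i<n$. Let $\tau=t-s$.

\emph{Step 1: the fluctuation.} Let $F_k=\nabla^jT^n_{s,t}(x,y)$. The field $B^n$, for $n\ge2$, enters only through the deterministic term $\cI_{s,t}[B^n]$, so it plays no role in this step. By \eqref{Der} and the induction hypothesis, for $s<r<t$,
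$$
\|\partial F_k(r,z)\|_m\le C\tau^{(n-1)\gamma}(r-s)^{-\frac j\a}(t-r)^{-\frac1\a}\Theta_{L(r-s)}(z-x)\Theta_{L(t-r)}(y-z).
$$
Take the $L^{p'}$ norm in $z$ by \eqref{T3}. The resulting singularities at $r=s$ and $r=t$ have order at most $\frac1\a+\frac d{\a p}$, which is less than $\frac1{q'}$ by \eqref{KR}. So the $\mX$ norm of the right side is $\lesssim\tau^{(n-1)\gamma+\gamma_*-j/\a}\Theta_\tau$. Convolution with $\check\eta_k$ is a contraction of $\mX$, and Lemma \ref{LePo} gives
$$
T^n_{s,t}-\bE T^n_{s,t}=\cO_\tau(\tau^{n\gamma}).
$$

Since $p',q'<\infty$, dominated convergence shows that $\partial F_k$ converges in $L^m(\bP;\mX)$. Then $DF_k=\check\eta_k*\partial F_k$ has the same limit. By Lemma \ref{LePo} applied to $F_k-F_l$, the kernel $T^n_{s,t}-\bE T^n_{s,t}$ is convergent.

If $n=1$, then $F_k=\<b,DF_k\>$ with $DF_k$ deterministic, and the last claim of Lemma \ref{LePo} proves \eqref{Tn}. From now on $n\ge2$.

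\emph{Step 2: the counterterm.} For dyadic $I$ of length $h$, define
$$
\Xi_I=\sum_{i=1}^{n-1}\bE\big[T^i_{I'}T^{n-i}_{I''}\big].
$$
Then $\Xi_I1=0$. By Lemma \ref{LeProd}, $\Xi_I=\cO_h(h^{n\gamma})$ and $\Xi_I$ is convergent. By \eqref{crude} we also have $\Xi_I=\cO_h(C_kh^{2\rho})$. Let $w_h$ be given on $[0,1)\times\R^d$ by \eqref{defw} with $U_I=\Xi_I$. It converges pointwise as $k\to\infty$, and
\begin{equation}\label{wh}
\|w_h\|_\infty\le Ch^{n\gamma-\rho},\qquad\|w_h\|_\infty\le C_kh^\rho .
\end{equation}
If $n\le n_0$ we set
$$
B^n=-\sum_{h\le1}w_h .
$$
For fixed $k$ the series converges uniformly, by the second bound.

\emph{Step 3: the mean on dyadic intervals.} Let $J=[s,t)$ be dyadic, and put $M_I=\bE T^n_I-\cI_I[B^n]$. By \eqref{Chen},
$$
M_I=M_{I'}P_{|I|/2}+P_{|I|/2}M_{I''}+\Xi_I .
$$
Iterating down to length $h$, we obtain
$$
M_J=\sum_{I\subset J,\ |I|>h}P_{u-s}\Xi_IP_{t-v}+\sum_{I\subset J,\ |I|=h}P_{u-s}M_IP_{t-v}.
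$$
The kernel $M_I$ is the mean of words of length at least two, so $M_I=\cO_h(C_kh^{2\rho})$ when $|I|=h$. By Lemma \ref{LeRie} and \eqref{Iw}, the second sum is $\cO_\tau(C_kh^\rho)$. For fixed $k$ it vanishes as $h\to0$.

Now apply Lemma \ref{LeRie} to each level of the first sum. This gives
\begin{equation}\label{mean}
\bE T^n_J=\sum_{h\le\tau}E_h+\cI_J[w],\qquad w=B^n+\sum_{h\le\tau}w_h ,
\end{equation}
where $E_h=\cO_\tau(h^{(n-1)\gamma}\tau^\gamma)$. Since $n\ge2$, the sum of the $E_h$ is $\cO_\tau(\tau^{n\gamma})$.

If $n\le n_0$, then $w=-\sum_{h>\tau}w_h$ and $n\gamma<\rho$. If $n>n_0$, then $w=\sum_{h\le\tau}w_h$ and $n\gamma>\rho$. In both cases the first bound in \eqref{wh} gives $\|w\|_\infty\le C\tau^{n\gamma-\rho}$. By \eqref{Iw}, $\bE T^n_J=\cO_\tau(\tau^{n\gamma})$.

Each $E_h$ and each $w_h$ converges as $k\to\infty$, and all the series are dominated uniformly in $k$. So $\bE T^n_J$ is convergent. With Step 1, this proves \eqref{Tn} for dyadic intervals.

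\emph{Step 4: general intervals.} The maximal dyadic intervals $J=[u,v)$ in $[s,t)$ cover it up to a null set, and at most two of them have any given length. Sort the words by the interval that contains $r_1$. This gives
$$
T^n_{s,t}=\sum_J\sum_{i=1}^nP_{u-s}\,T^i_J\,T^{n-i}_{v,t},
$$
where $P_0$ is the identity and $T^i_{t,t}=0$ for $i\ge1$. By Lemma \ref{LeProd}, each term is convergent and is $\cO_\tau(|J|^{i\gamma}\tau^{(n-i)\gamma})$. Summation proves \eqref{Tn}.

\emph{Step 5: symmetries.} Each assertion follows by induction on $n$. If $b$ does not depend on time, then $\Xi_I$ depends only on $|I|$, so $w_h$ does not depend on time. If $\sL$ is of type (a) and $b$ is stationary, then $\Xi_I(x,y)$ depends only on $|I|$ and $y-x$, so $w_h$ is constant. If the data are symmetric, then $\Xi_I(x,y)$ is an even function of $y-x$, so $w_h=0$.
\end{proof}

\section{Convergence of the Transition Functions}

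Fix $N$ with $N\gamma\ge3$, and put $S_{s,t}=S^k_{s,t}=\sum_{n=0}^NT^n_{s,t}$. We show that $S_I$ approximates $Q^k_I$ to order $|I|^2$, uniformly in $k$. Since $b$ has no global bound, at time scale $h$ we work in the ball of radius $R_h=h^{-4}$.

Moment bounds become uniform bounds as follows. For $m>d$, Morrey's inequality on balls of radius $h^{1/\a}$ gives
\begin{equation}\label{Morrey}
\sup_{|x|\le R_h}|G|^m\le Ch^{-d/\a}\int_{|x|\le R_h+1}\big(|G|^m+h^{m/\a}|\nabla G|^m\big)\d x .
\end{equation}
Suppose that $\|G(x)\|_m+h^{1/\a}\|\nabla G(x)\|_m\le C_m\lambda$ for all $m$ and $|x|\le R_h+1$. Taking $m$ large in \eqref{Morrey}, we get for all $\varepsilon,M>0$
\begin{equation}\label{sup}
\bP\Big(\sup_{|x|\le R_h}|G|>\lambda h^{-\varepsilon}\Big)\le C_{\varepsilon,M}h^M .
\end{equation}

For $h\le1/8$, let $\Omega_{k,h}$ be the event that, for all dyadic $I$ with $|I|\le h$ and all $|x|\le R_{|I|}$,
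\begin{gather}
\sum_{n=1}^N\|T^n_I(x)\|_\var\le|I|^{\gamma/2},\qquad\int|y-x|\,|S_I(x,y)|\d y\le1,\label{G1}\\
\|(S_{I'}S_{I''}-S_I)(x)\|_\var\le|I|^2,\label{G2}\\
\int_{|y|>R_{|I|/2}}|S_{I'}(x,y)|\big(1+\|S_{I''}(y)\|_\var\big)\d y\le|I|^2.\label{G3}
\end{gather}
By Theorem \ref{ThT}, \eqref{sup} applies at scale $|I|$ to the four left sides, with $\lambda=|I|^\gamma$, $|I|^{1/\a}$, $|I|^3$ and $|I|^4$ respectively. For \eqref{G2}, note that by \eqref{Chen} only products of total degree greater than $N$ remain. For \eqref{G3}, note that $|y-x|\ge R_{|I|}$ on the domain of integration. Summing over $I$,
\begin{equation}\label{good}
\sup_k\bP(\Omega_{k,h}^c)\le C_Mh^M\quad\text{for every }M .
\end{equation}
The events $\Omega_{k,h}$ increase as $h$ decreases.

\begin{lemma}\label{LeQ}
Almost surely on $\Omega_{k,h}$ the following hold, with deterministic $C$.
\begin{enumerate}
\item $\|(Q^k_I-S_I)(x)\|_\var\le C|I|^2$ if $I$ is dyadic, $|I|\le h$ and $|x|\le R_{|I|}$.
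\item $\|(Q^k_{s,t}-P_{t-s})(x)\|_\var\le Ch^{\gamma/2}$ if $t-s\le h$ and $|x|\le R_h/2$.
\item $\mP^k_{s,x}(\sup_t|X_t|>3h^{-3})\le Ch^{\gamma/2}$ if $|x|\le h^{-3}/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For dyadic $\delta\le h$, let $e_\delta$ be the supremum of $\delta^{-1}\|(Q^k_I-S_I)(x)\|_\var$ over $|I|=\delta$ and $|x|\le R_\delta$.

We first show that $e_\delta\to0$ as $\delta\to0$, for fixed $k$ and $b$. Iterate \eqref{Duh} $N+1$ times. This writes $Q^k_I-S_I$ as a finite sum of words of degree greater than $N$ and length $\ell\le N+1$; when $\ell=N+1$ the first factor $P$ is replaced by $Q^k$. Each factor $B^n$ has $n\le n_0$, so $\ell\rho\ge\ell n_0\gamma>N\gamma\ge3$. By \eqref{growth} with $\varepsilon=\frac1{4(N+1)}$, each word has total variation at most $C_k(b)\<x\>^{1/4}\delta^3$. Hence $e_\delta\le C_k(b)\delta$.

Next we use the identity
$$
Q^k_I-S_I=(Q^k_{I'}-S_{I'})Q^k_{I''}+S_{I'}(Q^k_{I''}-S_{I''})+(S_{I'}S_{I''}-S_I).
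$$
The kernel $Q^k_{I''}$ is Markov, and $\|S_{I'}(x)\|_\var\le1+\delta^{\gamma/2}$. In the middle term, the region $|y|>R_{\delta/2}$ is controlled by \eqref{G3}. Therefore
$$
e_\delta\le(1+\delta^{\gamma/2})\,e_{\delta/2}+2\delta .
$$
The product of the factors $1+\delta^{\gamma/2}$ over dyadic $\delta$ is finite. Iterating and using $e_\delta\to0$, we get $e_\delta\le C\delta$, with $C$ depending only on $\gamma$.

(2) Telescope over the maximal dyadic intervals $J=[u,v)$ in $[s,t)$:
$$
Q^k_{s,t}-P_{t-s}=\sum_JP_{u-s}(Q^k_J-P_{|J|})Q^k_{v,t}.
$$
The boundary terms vanish for fixed $k$, by \eqref{Duh}. The measure $P_{u-s}(x,\cdot)$ gives mass at most $C|J|^4$ to $\{|y|>R_{|J|}\}$. By (1) and \eqref{G1}, the term indexed by $J$ has total variation at most $C|J|^{\gamma/2}$. Now sum over $J$.

(3) We may assume that $h$ is small. Call the multiples of $h$ grid times. By (2), $|X|\le h^{-3}$ at the first grid time after $s$, except with probability $Ch^{\gamma/2}$. By (1) and \eqref{G1}, a grid step from a point with $|x|\le R_h$ is longer than $h^{-2}$ with probability at most $Ch^2$. There are at most $1/h$ steps. So, except with probability $Ch^{\gamma/2}$, we have $|X|\le2h^{-3}$ at all grid times.

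Let $\sigma$ be the first time that $|X|>3h^{-3}$. The jump kernel of $X$ is that of $\sL$, so a jump longer than $h^{-3}$ occurs with probability at most $Ch^3$. If there is none, then $|X_\sigma|\le4h^{-3}\le R_h/2$ on $\{\sigma\le1\}$. By (2) and the strong Markov property, from such a position the process has $|X|>2h^{-3}$ at the next grid time with probability at least $1/2$. This proves (3).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Main}]
Part (3) is contained in Theorem \ref{ThT}.

(1) Let $|x|\le R\le h^{-3}/2$ and work on $\Omega_{k,h}\cap\Omega_{l,h}$. Observe the processes with indices $k$ and $l$ at time $s$, at the grid times in $(s,t)$, and at time $t$. Couple each step optimally, as long as the two agree and stay in $\{|y|\le3h^{-3}\}$. Use Lemma \ref{LeQ}(2) for the first and last steps, (1) for the other steps, and (3) for the exit probability. This gives
$$
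\|(Q^k_{s,t}-Q^l_{s,t})(x)\|_\var\le Ch^{\gamma/2}+\sum_{|I|=h}\ \sup_{|y|\le R_h}\|(S^k_I-S^l_I)(y)\|_\var .
$$
For fixed $h$ the sum tends to $0$ in $L^m(\bP)$ as $k,l\to\infty$, by \eqref{Morrey}, Theorem \ref{ThT} and dominated convergence. With \eqref{good}, this shows that $Q^k$ is Cauchy in probability for the distances in \eqref{TV}.

A subsequence converges almost surely for all $R$, and this defines $Q$. Total mass one, the Chapman--Kolmogorov identity, and the last two properties in Lemma \ref{LeCl} pass to the limit. The counterterm $c_k$ is determined by the law of $b_k$. So we may interlace two sequences of mollifiers, which shows that they have the same limit.

(2) Let $\varphi_I=h^{-1}\int_I\varphi(r,\cdot)\d r$. Up to a deterministic term, $\<G_hf,\varphi\>$ is the limit in $L^2(\bP)$ of $\sum_{|I|=h}\<\varphi_I,Q^k_If\>$ as $k\to\infty$. By Lemma \ref{LeQ}(1) and \eqref{good}, replacing $Q^k_I$ by $S_I$ costs $O(h)$ in $L^2(\bP)$, uniformly in $k$.

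Let $F^n=\sum_I\<\varphi_I,T^n_If\>$. By \eqref{Der}, for $r\in I=[u,v)$,
$$
\partial F^n(r,z)=\sum_{i=0}^{n-1}\big((T^i_{u,r})^*\varphi_I\big)(z)\,\nabla T^{n-1-i}_{r,v}f(z).
$$
Since $f$ is Lipschitz and $(\nabla T^i)1=0$, we have $\|\nabla T^i_{r,v}f(z)\|_m\le Ch^{i\gamma}$. Also $\|(T^i_{u,r})^*\varphi_I\|_m\le Ch^{i\gamma}|\varphi_I|*\Theta_{L(r-u)}$. Lemma \ref{LePo} gives $\|F^n-\bE F^n\|_2\le Ch^{(n-1)\gamma}$, so only $n=1$ contributes as $h\to0$.

As $k\to\infty$, $F^1\to\<b,\psi_h\>$, where $\psi_h(r)=(P^*_{r-u}\varphi_I)\nabla P_{v-r}f$ for $r\in I$. We have $\nabla P_tf-\nabla f=\int_0^t\nabla P_r\sL f\d r=O(t^\rho)$. The semigroup $P^*_t$ is weakly, hence strongly, continuous on $L^2$. By \eqref{P1} it is then strongly continuous on $L^{p'}$. Thus $\psi_h\to\varphi\nabla f$ in $\mX$, and \eqref{H1} completes the proof.
\end{proof}

\section{Martingale Problem and Weak Solution}

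Let $T\le1$, and let $f$ and $g$ be bounded and continuous. By \eqref{TV}, the mild solutions of \eqref{PDE} with drift $b_k+c_k$ and terminal value $g$ at time $T$ converge locally uniformly, in probability. Their limit is
\begin{equation}\label{u}
u(t,\cdot)=Q_{t,T}g+\int_t^TQ_{t,r}f(r,\cdot)\d r .
\end{equation}

\begin{definition}[Martingale problem]\label{DefMP}
A probability measure $\mP$ on $\mD$ solves the martingale problem from $(s,x)$ if $X_t=x$ for $t\le s$ and, for all $T\in(s,1]$ and $f,g,u$ as in \eqref{u}, the process
$$
u(t,X_t)+\int_s^tf(r,X_r)\d r,\qquad s\le t\le T,
$$
is a $\mP$-martingale in the canonical filtration.
\end{definition}

\begin{proof}[\bf Proof of Corollary \ref{CorMP}]
Taking $f=0$ shows that any solution is Markov with transition function $Q$. Conversely, such a Markov law is a solution. It remains to construct this law on $\mD$ and to prove convergence.

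Work along a subsequence for which \eqref{TV} holds almost surely for all $R$. Fix $b$ and $h_0$, and consider the indices $k$ for which $\Omega_{k,h_0}$ occurs. Lemma \ref{LeQ} applies to them for every $h\le h_0$. Part (3) gives compact containment. For small $h$, a stopping time $\sigma$ and $\delta\le h$, parts (2) and (3) give
$$
\mP^k_{s,x}\big(|X_{(\sigma+\delta)\wedge1}-X_\sigma|>\varepsilon\big)\le Ch^{\gamma/2}+Ch^{1/\a}/\varepsilon .
$$
By Aldous' criterion these laws are tight, and their limit points have no fixed times of discontinuity. By \eqref{TV}, every limit point is Markov with transition function $Q$.

By \eqref{good} and Fatou's lemma, almost surely there is an $h_0$ such that $\Omega_{k,h_0}$ occurs for infinitely many $k$. This gives existence for all $(s,x)$ at once. We have also shown that $\1_{\Omega_{k,h_0}}\mathrm{dist}(\mP^k_{s,x},\mP_{s,x})\to0$ almost surely, for each $h_0$, in the Prokhorov distance. With \eqref{good}, this is convergence in probability. Every subsequence has a further subsequence of this kind, so the whole sequence converges.
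\end{proof}

For the rest of the section the data are symmetric, so $c_k=0$. Put $g=b_k-b_l$. With $T^n$ built from $b_k$, define
$$
a^n_{s,t}=\int_s^tT^n_{s,r}\,g_r\d r,\qquad a_{s,t}=\sum_{n=0}^Na^n_{s,t}.
$$

\begin{lemma}\label{LeA}
For $j=0,1$ and $m<\infty$, uniformly in $k,l,x$,
$$
\|\nabla^ja^n_{s,t}(x)\|_m\le C(t-s)^{(n+1)\gamma+(1-j)/\a}.
$$
For fixed $s,t,x$, the left side tends to $0$ as $k,l\to\infty$.
\end{lemma}

\begin{proof}
By symmetry $\bE a^n_{s,t}$ is both constant and odd in $x$, so it vanishes. Put $H^i(r,z)=\1_{(s,t)}(r)\nabla^jT^i_{s,r}(x,z)$. Then
$$
D\big[\nabla^ja^n_{s,t}(x)\big]=(\check\eta_k-\check\eta_l)*H^n+\check\eta_k*\sum_{i=0}^{n-1}H^i\,\nabla a^{n-1-i}_{\cdot,t}.
$$
By Theorem \ref{ThT} and $\|\Theta_r\|_{L^{p'}}=Cr^{-d/(\a p)}$,
$$
\Big\|\sup_k\|H^i\|_m\Big\|_\mX\le C(t-s)^{i\gamma+\gamma_*+(1-j)/\a}.
$$
The bound follows from Lemma \ref{LePo} by induction on $n$. As $k,l\to\infty$, the first term of the derivative tends to $0$ in $L^m(\bP;\mX)$, because $H^n$ converges there. The second term tends to $0$ by induction and dominated convergence.
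\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{ThSDE}]
Let $A^k_t=\int_0^tb_k(r,X_r)\d r$. We claim that
\begin{equation}\label{claim}
\lim_{k,l\to\infty}\bE\,\mE^k_{0,x}\big[\|A^k-A^l\|_\infty\wedge1\big]=0 .
\end{equation}
The argument follows the proof of L\^e's stochastic sewing lemma \cite{Le}.

By \eqref{Chen}, $a^n_I=a^n_{I'}+\sum_{i=0}^nT^i_{I'}a^{n-i}_{I''}$. Let $\bar a_I=a_I\1_{\{|x|\le R_{|I|}\}}$. Add to the definition of $\Omega_{k,h}$ the two conditions
$$
|a_I(x)|\le|I|^{\frac1\a+\frac\gamma2},\qquad|(a_{I'}+S_{I'}\bar a_{I''}-a_I)(x)|\le|I|^2 .
$$
By Lemma \ref{LeA}, \eqref{sup} applies to them with $\lambda=|I|^{1/\a+\gamma}$ and $\lambda=|I|^3$, as it did to \eqref{G1}--\eqref{G3}. So \eqref{good} still holds, uniformly in $k$ and $l$. We work on this event.

For dyadic $\delta\le h$ and $I=[u,v)$ of length $\delta$, put
$$
\xi_I=\1_{\{|X_u|\le R_\delta\}}\big(a_{I'}(X_u)+\bar a_{I''}(X_{u+\delta/2})-a_I(X_u)\big).
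$$
Then $|\xi_I|\le3\delta^{1/\a+\gamma/2}$. By the Markov property and Lemma \ref{LeQ}(1), the conditional mean of $\xi_I$ given the past at time $u$ is $O(\delta^2)$. Since $\a\le2$, Doob's inequality gives
$$
\mE^k_{0,x}\sup_t\Big|\sum_{|I|=\delta,\ I\subset[0,t)}\xi_I\Big|\le C\big(\delta^{\frac1\a+\frac\gamma2-\frac12}+\delta\big)\le C\delta^{\gamma/2}.
$$

Let $\Sigma_\delta(t)=\sum_{|I|=\delta,\,I\subset[0,t)}\bar a_I(X_u)$. On $\{\sup_t|X_t|\le R_h\}$, the difference $\Sigma_{\delta/2}(t)-\Sigma_\delta(t)$ equals the above sum of the $\xi_I$, up to one term of size at most $\delta^{1/\a}$. For fixed $k,l$ we have $a_I(x)=\delta g(u,x)+o(\delta)$ locally uniformly, by \eqref{growth} and the continuity of $g$. Hence $\Sigma_\delta\to A^k-A^l$ uniformly as $\delta\to0$, for every path. Summing over $\delta$ and using Lemma \ref{LeQ}(3), we get for small $h$
$$
\mE^k_{0,x}\big[\|A^k-A^l\|_\infty\wedge1\big]\le Ch^{\gamma/2}+\sum_{|I|=h}\ \sup_{|y|\le R_h}|a_I(y)| .
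$$
For fixed $h$ the last sum tends to $0$ in $L^m(\bP)$ as $k,l\to\infty$, by Lemma \ref{LeA} and \eqref{Morrey}. Letting $h\to0$ proves \eqref{claim}.

For fixed $b$, each $A^l$ is a continuous map from $\mD$ to $C([0,1];\R^d)$. By Corollary \ref{CorMP},
$$
\bE\,\mE_{0,x}\big[\|A^l-A^{l'}\|_\infty\wedge1\big]=\lim_k\bE\,\mE^k_{0,x}\big[\|A^l-A^{l'}\|_\infty\wedge1\big],
$$
and by \eqref{claim} this tends to $0$ as $l,l'\to\infty$. So $A^l$ converges to a continuous adapted process $A$.

Finally put $Z^k=X-x-A^k$, and let $\Psi$ be the characteristic exponent of $\sL$. Let $s<t$ and $\theta\in\R^d$, and let $H$ be a bounded continuous function of the values of $X$ at finitely many times in $[0,s]$. Under $\mP^k_{0,x}$ the process $Z^k$ is the driving noise, so
$$
\mE^k_{0,x}\Big[H\big(e^{\mathrm i\theta\cdot(Z^k_t-Z^k_s)}-e^{-(t-s)\Psi(\theta)}\big)\Big]=0 .
$$
Replace $Z^k$ by $Z^l$, with an error controlled by \eqref{claim}. Let $k\to\infty$, using that $\mP_{0,x}$ has no fixed times of discontinuity, and then let $l\to\infty$. The identity follows for $Z$ under $\mP_{0,x}$, for almost every $b$. A countable determining family of $(s,t,\theta,H)$ and right continuity complete the proof.
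\end{proof}

\end{document}
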